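# Decomposition of divergence free vector fields in phase space and simplicity of conservative diffeomorphism groups of finite smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a partition of divergence free vector fields on a closed $n$-manifold, without loss of derivatives. One piece is smooth, and the others become arbitrarily small in total after being moved by volume preserving maps. With this partition we extend the theorems of Thurston and Banyaga to finite smoothness. For volume preserving diffeomorphisms, the kernel of the flux is simple and equals the commutator subgroup in every Hölder class $C^s$ with $s>1$, $s\notin\mathbb N$, and in every Sobolev class $H^{s,p}$ with $1<p<\infty$, $s>1+n/p$. For symplectic diffeomorphisms the same holds in every class $H^{s,2}$ with $s>1+n/2$, and in the other classes above when $s>n-1$. The classes $C^r$ with integer $r$ are not covered.

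## 1. Introduction

The subject of this paper is the algebraic structure of groups of conservative diffeomorphisms with finitely many derivatives. Let $M$ be a closed connected manifold of dimension $n\ge2$ with a smooth volume form or symplectic form $\Omega$. A map or a vector field is called *conservative* if it preserves $\Omega$. Thurston [14] and Banyaga [2] proved in the 1970s that the $C^\infty$ conservative diffeomorphisms of zero flux form a simple group. The problem is whether this remains true in finite smoothness.

Our tool is a refinement of the divergence free partition of Wang and Yang [17]. They use the Hodge theorem to find a potential for a divergence free field, and then cut the potential instead of the field. The pieces are divergence free, and they are as regular as the field because the potential has one more derivative.

We cut the potential in frequency as well as in space. Let $\|\cdot\|_s$ be the norm of one of the classes in (i) or (ii) below. Our first result says that, given $\theta>0$, every conservative field splits into conservative pieces with
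$$v=v_0+v_1+\dots+v_J,\qquad \sum_{j=1}^J\|a_{j*}v_j\|_s\le\theta\|v\|_s. \tag{1.1}$$
Here $v_0$ is smooth, and the $a_j$ are piecewise affine conservative maps independent of $v$. In the volume case $v_j$ is close to a shear, and $a_j$ compresses the direction of the shear and stretches all other directions.

This partition has a nonlinear counterpart. Every conservative diffeomorphism $f$ near the identity can be written as
$$f=g_J\cdots g_1\,\sigma\,\tilde g_1^{-1}\cdots\tilde g_J^{-1},\qquad \tilde g_j=a_jg_ja_j^{-1}, \tag{1.2}$$
where $\sigma$ is smooth and the $g_j$ have the same smoothness as $f$.

Let $\mathcal G$ be the identity component of the conservative group in the given class, and let $\mathcal H$ be the kernel of the flux. From (1.2) we deduce our main result, Theorem 5.1:
$$\mathcal H\ \text{is simple, and}\ \ \mathcal H=[\mathcal G,\mathcal G]. \tag{1.3}$$
It holds in the following cases.

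(i) $\Omega$ is a volume form, and the class is $C^s$ with $s>1$, $s\notin\mathbb N$, or $H^{s,p}$ with $1<p<\infty$, $s>1+n/p$.

(ii) $\Omega$ is symplectic, and the class is $H^{s,2}$ with $s>1+n/2$, or any class in (i) with $s>n-1$.

In particular, (1.3) holds for the volume preserving and symplectic Sobolev groups of Ebin and Marsden [8] on closed manifolds, for every $s>1+n/2$. To our knowledge it was not known in any class of finite smoothness $s\ge1$. The result can be compared with what happens for homeomorphisms. There the analogous group is simple for $n\ge3$, by Fathi [10], but it is not simple on surfaces [5, 6]. By (1.3), area preserving maps of class $C^{1,\alpha}$ behave like smooth ones for every $0<\alpha<1$.

The closest earlier work in finite smoothness concerns other groups. Mather [11] proved simplicity of the identity component of the full $C^r$ diffeomorphism group for $r\neq n+1$, and Tsuboi [16] treated contactomorphisms of low regularity. Mather's method conjugates by dilations, which are not conservative. The proofs of Thurston and Banyaga rest on Herman's small divisor theorem, which loses derivatives.

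We borrow several ideas. From Mather we take the plan of reducing a norm by conjugation and then applying Schauder's theorem; (1.1) replaces his dilations. Angular frequency decompositions are classical [13], and Baladi and Tsujii [1] use them to exploit hyperbolicity. The linearization of the constraint follows [8], the correction of small errors is in the spirit of [7], and the last algebraic step is the commutator trick of [9]. The smooth theorems of Thurston and Banyaga are used as input.

Section 2 collects facts on function spaces and the flux. Section 3 proves (1.1), Section 4 proves (1.2), and Section 5 proves (1.3).

## 2. Preliminary facts for diffeomorphisms of class $X^s$

Let $k$ be the degree of $\Omega$, so that $k=n$ or $k=2$. The map $v\mapsto v^\flat=\iota_v\Omega$ identifies vector fields with $(k-1)$-forms, and $v$ is conservative exactly when $dv^\flat=0$.

Fix $1<p\le\infty$. Let $X^t$ be the Bessel potential space $H^{t,p}$ if $p<\infty$, and the Hölder space $C^t$ if $p=\infty$. Its norm is $\|\cdot\|_t$. We assume throughout that
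$$s>1+n/p,\qquad s\notin\mathbb N\ \text{ if }p=\infty, \tag{2.1}$$
$$p=2\ \text{ or }\ s>n-1\quad\text{in the symplectic case.} \tag{2.2}$$
The space of conservative fields in $X^s(M)$ is denoted by $V$.

Embed $M$ in some $\mathbb R^d$ and give it the induced metric. For $h:M\to M$ put $\delta(h)=h-\mathrm{id}$ and $|h|=\|\delta(h)\|_s$. Then
$$\delta(gh)=\delta(g)\circ h+\delta(h). \tag{2.3}$$

Fix $\varphi\in C_c^\infty(-1,1)$ with $\varphi\ge0$ and $\sum_{l\in\mathbb Z}\varphi(\cdot-l)=1$. Put $\rho(x)=\prod_{a=1}^n\varphi(x_a)$.

**Lemma 2.1** ([12, 15]). *The following hold on $M$. Parts (a)–(c) also hold on $\mathbb R^n$ for functions supported in a fixed ball, and (d) is a statement on $\mathbb R^n$.*

*(a) $X^{s-1}$ and $X^s$ are algebras, and $X^{s-1}$ multiplies $X^t$ for $0<t\le s-1$.*

*(b) Let $t\in\{s-1,s\}$, and let $F(x,z)$ be smooth with $F(x,0)=0$. On bounded subsets of $X^t$, the map $u\mapsto F(\cdot,u)$ is Lipschitz in $X^t$. If also $\partial_zF(x,0)=0$, then on such sets*
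$$\|F(\cdot,u)-F(\cdot,u')\|_t\le C(\|u\|_t+\|u'\|_t)\|u-u'\|_t .$$

*(c) Closed balls of $X^s$ are compact in $C^1$. Hence the $L^2$, $C^0$ and $C^1$ topologies agree on them.*

*(d) For $t>0$, the norm $\|u\|_t$ is equivalent to the $\ell^p(\mathbb Z^n)$ norm of the sequence $\|\rho(\cdot-q)u\|_t$.*

**Lemma 2.2.** *Let $h$ be a $C^1$ diffeomorphism of class $X^s$, either of $M$ or of $\mathbb R^n$ with support in a fixed ball. Then $h^{-1}$ is of class $X^s$, and*
$$\|u\circ h^{\pm1}\|_t\le C\|u\|_t,\qquad t\in\{s-1,s\}.$$
*The constant depends only on bounds for $\|h-\mathrm{id}\|_s$ and $\sup|\nabla h^{-1}|$.*

**Proof of Lemma 2.2.** Let $t_0\in(0,1]$ satisfy $s-t_0\in\mathbb N$. For $t=t_0$ the estimate holds for all bi-Lipschitz maps. This is immediate if $p=\infty$, and follows by interpolation between $L^p$ and $W^{1,p}$ otherwise. We pass from $t$ to $t+1\le s$ using Lemma 2.1(a),(b) and the formulas
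$$\nabla(u\circ h)=(\nabla u\circ h)\nabla h,\qquad \nabla(u\circ h^{-1})=\big(\nabla u\,(\nabla h)^{-1}\big)\circ h^{-1}.$$
Finally, $h^{-1}-\mathrm{id}=-(h-\mathrm{id})\circ h^{-1}$. ∎

**Lemma 2.3** (Costabel and McIntosh [4, Section 3]). *Let $Q\subset\mathbb R^n$ be a closed parallelepiped. There is a pseudodifferential operator $T$ of class $S^{-1}_{1,0}$, from $k$-forms to $(k-1)$-forms, which preserves the property of being supported in $Q$. It satisfies $dT\beta=\beta$ for every closed $k$-form $\beta$ supported in $Q$, provided that $\int\beta=0$ when $k=n$.*

In particular, on forms supported in $Q$, the operator $T$ is bounded from $X^{s-1}$ to $X^s$ and on $L^2$.

We next recall the flux. Let $(f_t)$ be a $C^0$-continuous path of conservative $C^1$ diffeomorphisms with $f_0=\mathrm{id}$. Deform it with fixed ends to a $C^1$ homotopy $F:[0,1]\times M\to M$, and put
$$\mathrm{Flux}(f_t)=\Big[\int_0^1\iota_{\partial_t}F^*\Omega\,dt\Big]\in H^{k-1}(M;\mathbb R).$$
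By Stokes' theorem the form is closed, and its class depends only on the homotopy class of the path in $C^0(M,M)$ with fixed ends. This has three consequences.

(F1) The flux is additive under pointwise products of paths, since $(f_tg_t)$ is homotopic to $(g_t)$ followed by $(f_tg_1)$.

(F2) Two paths with the same endpoint that stay uniformly close to the identity have the same flux.

(F3) A path supported in a convex compact subset of a chart has zero flux. Indeed, the linear homotopy gives a closed form of degree $k-1<n$ supported in that set, and such a form is exact.

A path of conservative diffeomorphisms of class $X^s$ starting at the identity is *admissible* if it is continuous in the norm of $X^s$. Let $\mathcal G$ be the set of endpoints of admissible paths, and $\mathcal H$ the set of endpoints of those with zero flux.

By Lemma 2.2, right translations are norm continuous. Concatenation therefore shows that $\mathcal G$ is a group. By (F1), $\mathcal H$ is a normal subgroup and
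$$\mathcal G/\mathcal H\cong H^{k-1}(M;\mathbb R)/\Gamma, \tag{2.4}$$
where $\Gamma$ is the group of fluxes of admissible loops. Define $\mathcal G^\infty$ and $\mathcal H^\infty$ in the same way, using smooth isotopies.

**Lemma 2.4** (Thurston [14], Banyaga [2]; see [3, Chapters 4 and 5]). *The group $\mathcal H^\infty$ is simple.*

Write $B_r$ for the ball of radius $r$ about $0$ in $\mathbb R^n$. After multiplying $\Omega$ by a constant, we fix finitely many charts $\kappa_i:B_5\to M$ in which $\Omega$ is standard, such that the sets $\kappa_i(B_1)$ cover $M$. Unless stated otherwise, constants $C$ depend only on $M,\Omega,s,p$ and choices fixed once and for all.

**Lemma 2.5.** *Let $Y_t$, $0\le t\le1$, be a smooth family of conservative fields on a chart $B_5$. On any set whose trajectories stay in $B_4$, its time-one map agrees with an element of $\mathcal H^\infty$.*

**Proof of Lemma 2.5.** Write $Y_t^\flat=d\tau_t$ by the Poincaré lemma. Multiply $\tau_t$ by a function in $C_c^\infty(B_5)$ equal to $1$ on $B_4$. The corresponding fields on $M$ generate an isotopy of zero flux. ∎

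## 3. Divergence free partition in phase space: an application of the Hodge theorem

A *block* is a pair $(U,a)$, given in one of the charts, with the following properties. The set $U\subset B_3$ is a finite union of pairwise disjoint closed parallelepipeds, called *cells*. The map $a:U\to B_3$ is injective, and on each cell it is affine and agrees with an element of $\mathcal H^\infty$.

For a field $u$ supported in $U$, we extend $a_*u$ by zero. If $g=\mathrm{id}+u$ is a diffeomorphism supported in $U$, then it preserves each cell, and
$$aga^{-1}=\mathrm{id}+a_*u. \tag{3.1}$$

**Theorem 3.1.** *For every $\theta>0$ there are blocks $(U_j,a_j)$ and compact sets $K_j\subset\operatorname{int}U_j$, $1\le j\le J$, and bounded linear operators $E_0,\dots,E_J:V\to V$ with $\sum_{j=0}^JE_j=\mathrm{id}$, such that for all $v\in V$:*

*(a) $\|E_0v\|_{C^r}\le C_{\theta,r}\|v\|_{L^2}$ for every $r$;*

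*(b) $\operatorname{supp}E_jv\subset K_j$ and $\|E_jv\|_{L^2}\le C_\theta\|v\|_{L^2}$ for $j\ge1$;*

*(c) $\sum_{j=1}^J\|a_{j*}E_jv\|_s\le\theta\|v\|_s$.*

We need two lemmas on $\mathbb R^n$. The spectrum of a function means the support of its Fourier transform.

Let $\lambda\ge2$, let $\det A=1$, and let $m$ be smooth on $\mathbb R^n\setminus\{0\}$ and homogeneous of degree zero. Put $\tilde m(\zeta)=m(A^T\zeta)$. We call $(m,A)$ *$\lambda$-adapted* if, with constants independent of $\lambda$,
$$\|A\|\le C\lambda,\qquad |A^T\zeta|\ge C^{-1}\lambda|\zeta|\ \text{ on }\operatorname{supp}\tilde m,\qquad |\partial^\alpha\tilde m|\le C_\alpha\ \text{ on }\{|\zeta|=1\}. \tag{3.2}$$

**Lemma 3.2.** *Let $(m,A)$ be $\lambda$-adapted, let $t=s+1$, and let $F\in X^t(\mathbb R^n)$ have spectrum in $\{|\xi|\ge\lambda\}$. Then*
$$\|(m(D)F)\circ A^{-1}\|_t\le C\lambda^{-t}\|F\|_t .$$
*If $p=2$, the norm on the right can be replaced by $\|m(D)F\|_t$.*

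**Proof of Lemma 3.2.** Let $F_j$ be the Littlewood–Paley piece of $F$ at frequency $2^j$. It vanishes unless $r_j:=2^j/\lambda\ge1/2$. Put
$$G_j=(m(D)F_j)\circ A^{-1}=\tilde m(D)(F_j\circ A^{-1}).$$
By (3.2), $G_j$ has spectrum in $\{C^{-1}r_j\le|\zeta|\le Cr_j\}$. We may therefore multiply $\tilde m$ by a smooth cutoff to a slightly larger annulus. The resulting kernel is bounded by $Cr_j^n(1+r_j|x|)^{-n-1}$. Hence $|G_j|\le C\mathcal M(F_j\circ A^{-1})$, where $\mathcal M$ is the Hardy–Littlewood maximal operator.

If $p=\infty$, then
$$\Big\|\sum G_j\Big\|_t\le C\sup_j r_j^t\|G_j\|_{L^\infty}\le C\lambda^{-t}\|F\|_t.$$
If $p<\infty$, the Littlewood–Paley and Fefferman–Stein inequalities give
$$\Big\|\sum G_j\Big\|_t\le C\Big\|\Big(\sum r_j^{2t}|F_j\circ A^{-1}|^2\Big)^{1/2}\Big\|_{L^p}\le C\lambda^{-t}\|F\|_t,$$
where the last step uses $\det A=1$. The statement for $p=2$ follows directly from Plancherel's theorem and (3.2). ∎

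Fix a smooth function $\vartheta$ with $\vartheta=0$ on $B_1$ and $\vartheta=1$ outside $B_2$. Put
$$\gamma=\begin{cases}s-1&\text{in the volume case},\\ s+1-n/2&\text{in the symplectic case with }p=2,\\ s+1-n&\text{in the symplectic case with }p\ne2.\end{cases}$$
By (2.1) and (2.2), $\gamma>0$.

**Lemma 3.3.** *For every $\lambda\ge2$ there are linear conservative maps $A_1,\dots,A_N$ with the following property. For $R\ge\lambda$ and every compactly supported conservative $w\in X^s(\mathbb R^n)$, there are $(k-2)$-forms $\tau_\nu$ such that*
$$\sum_\nu d\tau_\nu=\vartheta(D/R)w^\flat,\qquad \sum_\nu\|A_{\nu*}\tau_\nu\|_{s+1}\le C\lambda^{-\gamma}\|w\|_s. \tag{3.3}$$
*Each $\tau_\nu$ is obtained from $w$ by a Fourier multiplier of class $S^{-1}_{1,0}$ supported in $\{|\xi|\ge R\}$. The constant $C$ is independent of $\lambda$ and $R$.*

**Proof of Lemma 3.3.** Choose smooth functions $\beta_i,\tilde\beta_i:\mathbb R^n\setminus\{0\}\to[0,1]$, $1\le i\le n$, homogeneous of degree zero, such that $\sum\beta_i=1$, $\tilde\beta_i=1$ on $\operatorname{supp}\beta_i$, and $|\xi_i|\ge c|\xi|$ on $\operatorname{supp}\tilde\beta_i$. Put
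$$\tau^{(i)}=\partial_i^{-1}\beta_i(D)\vartheta(D/R)\,\iota_{e_i}w^\flat .$$
Since $w^\flat$ is closed, Cartan's formula gives $\partial_iw^\flat=d\iota_{e_i}w^\flat$. Hence $\sum_id\tau^{(i)}=\vartheta(D/R)w^\flat$. Moreover $\|\tau^{(i)}\|_{s+1}\le C\|w\|_s$ uniformly in $R$. We now split each $\tau^{(i)}$.

*Step 1. The volume case.* Here $\tau^{(i)}=\sum_{j\ne i}F_{ij}\,\iota_{e_i}\iota_{e_j}\Omega$ with scalar functions $F_{ij}$. Fix $i\ne j$. For $l\in\mathbb Z$ put
$$m_l(\xi)=\tilde\beta_i(\xi)\,\varphi(\lambda^n\xi_j/\xi_i-l).$$
Then $\sum_lm_l=\tilde\beta_i$, so $F_{ij}=\sum_lm_l(D)F_{ij}$. Only indices with $|l|\le C\lambda^n$ occur.

Define $A_l$ by the following formulas for $\xi=A_l^T\zeta$:
$$\xi_a=\lambda\zeta_a\quad(a\ne j),\qquad \xi_j=\lambda^{1-n}(\zeta_j+l\zeta_i).$$
Then $\det A_l=1$, $\|A_l\|\le C\lambda$, and
$$\tilde m_l(\zeta)=\tilde\beta_i(\lambda^{-1}A_l^T\zeta)\,\varphi(\zeta_j/\zeta_i).$$
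On the support of $\tilde m_l$ we have $|\zeta|\le C|\zeta_i|=C|\xi_i|/\lambda$. It follows that $(m_l,A_l)$ is $\lambda$-adapted.

Next, $A_le_i=\lambda e_i$ and $A_le_j=\lambda^{1-n}(e_j+le_i)$. Therefore
$$A_{l*}(\iota_{e_i}\iota_{e_j}\Omega)=\lambda^{2-n}\iota_{e_i}\iota_{e_j}\Omega .$$
Take as the $\tau_\nu$ all the forms $(m_l(D)F_{ij})\,\iota_{e_i}\iota_{e_j}\Omega$. By Lemma 3.2, the sum of norms in (3.3) is at most
$$C\lambda^n\cdot\lambda^{2-n}\cdot\lambda^{-s-1}\|w\|_s=C\lambda^{1-s}\|w\|_s .$$

*Step 2. The symplectic case.* Now $F=\tau^{(i)}$ is a function. After a symplectic signed permutation of the coordinates, we may assume $i=1$. Write $n'=n/2$ and $\xi=(\xi',\xi'')\in\mathbb R^{n'}\times\mathbb R^{n'}$, with $\Omega=\sum_a dx'_a\wedge dx''_a$.

For $l\in\mathbb Z^{n'}$, let $\Sigma_l$ be the symmetric matrix whose first row and first column are $\lambda^{-2}l$ and whose other entries vanish. Put
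$$m_l(\xi)=\tilde\beta_1(\xi)\prod_{a=1}^{n'}\varphi\big(\lambda^2(\xi''-\Sigma_l\xi')_a/\xi_1\big).$$
For $a\ge2$ the argument of $\varphi$ is $\lambda^2\xi''_a/\xi_1-l_a$. For $a=1$ it is $-l_1$ plus a quantity independent of $l_1$. Summing first over $l_1$ gives $\sum_lm_l=\tilde\beta_1$. Only indices with $|l|\le C\lambda^2$ occur, and there are at most $C\lambda^n$ of them.

Define the symplectic matrix $A_l$ by
$$A_l^T(\zeta',\zeta'')=(\lambda\zeta',\ \lambda\Sigma_l\zeta'+\lambda^{-1}\zeta'').$$
Then $\tilde m_l(\zeta)=\tilde\beta_1(\lambda^{-1}A_l^T\zeta)\prod_a\varphi(\zeta''_a/\zeta_1)$. As in Step 1, $(m_l,A_l)$ is $\lambda$-adapted.

Take as the $\tau_\nu$ the functions $m_l(D)F$. Lemma 3.2 gives the bound $C\lambda^{n-s-1}\|w\|_s$. If $p=2$, then $\sum m_l^2\le1$ and the Cauchy–Schwarz inequality give
$$\sum_l\|m_l(D)F\|_{s+1}\le C\lambda^{n/2}\|F\|_{s+1}.$$
The last statement of Lemma 3.2 then yields the bound $C\lambda^{n/2-s-1}\|w\|_s$. ∎

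**Proof of Theorem 3.1.** We choose $\lambda$ large, then $\eta\in(0,1)$ small, and then $R$ large. The constants $C$ are independent of all three.

*Step 1. Partition in space.* This step is the construction of [17, Theorem 3.1]. By the Hodge theorem,
$$v^\flat=\alpha+d\tau,\qquad \tau=d^*\Delta^{-1}v^\flat,\qquad \|\tau\|_{s+1}\le C\|v\|_s,$$
where $\alpha$ is harmonic and $\Delta^{-1}$ is the Green operator. Let $\{\chi_i\}$ be a partition of unity subordinate to the sets $\kappa_i(B_1)$, and put $w_i^\flat=d(\chi_i\tau)$. Each $w_i$ is conservative and $\|w_i\|_s\le C\|v\|_s$.

We assign $\alpha$ to $E_0v$. From now on we treat one field $w=w_i$, in its chart.

*Step 2. Partition in frequency.* Apply Lemma 3.3. Fix $\chi\in C_c^\infty(B_2)$ equal to $1$ near $\overline{B_1}$. Then
$$w^\flat-\sum_\nu d(\chi\tau_\nu)=\chi\,(1-\vartheta(D/R))w^\flat-d\chi\wedge\sum_\nu\tau_\nu .$$
The left side is closed. The first term on the right is smooth. So is the second, because the kernels of our multipliers are smooth away from the origin and $d\chi$ vanishes near $\overline{B_1}$. Every $C^r$ norm of the right side is bounded by a multiple of $\|w\|_{L^2}$. We assign this form to $E_0v$ as well, which gives (a).

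*Step 3. Construction of the blocks.* Fix $\nu$ and write $A=A_\nu$. For $q\in\mathbb Z^n$ let $C_q=\eta(q+[-1,1]^n)$. Let $I$ be the set of $q$ such that $C_q$ meets $A(B_2)$.

For small $\eta$, all the sets $A^{-1}C_q$ with $q\in I$ lie in $B_3$. Since $\det A=1$, it follows that $\#I\le C\eta^{-n}$. On the other hand, $B_1$ contains at least $c\eta^{-n}$ of the disjoint cubes $C_{q'}$ with $q'\in3\mathbb Z^n$. We can therefore split $I$ into at most $C$ classes, each lying in one residue class modulo $3\mathbb Z^n$ and each admitting an injection $q\mapsto q'$ into this family of cubes.

For each class, with $q$ ranging over that class, define
$$U=\bigcup_qA^{-1}C_q,\qquad a(x)=Ax+\eta(q'-q)\ \text{ on }A^{-1}C_q,\qquad \tau_U=\sum_q\rho(Ax/\eta-q)\,\chi\tau_\nu .$$

We check that $(U,a)$ is a block. On a cell with centre $x_0$, we have $a(x)=x_1+A(x-x_0)$ with $x_1\in B_1$. Join the identity to $A$ by a smooth path $A(t)$ of linear conservative maps. If $\eta$ is small, the maps
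$$x\mapsto(1-t)x_0+tx_1+A(t)(x-x_0)$$
keep the cell inside $B_4$. So Lemma 2.5 applies.

The forms $\tau_U$ add up to $\chi\tau_\nu$. Let $(U_j,a_j)$ run through all these blocks, for all $i$ and $\nu$, and define $(E_jv)^\flat=d\tau_{U_j}$. Then $\sum_{j\ge0}E_j=\mathrm{id}$, and (b) holds.

*Step 4. The estimate.* Put $t=s+1$. For a function, or for the coefficients of a form, set $\|u\|_{t,\eta}=\eta^{n/p-t}\|u(\eta\,\cdot)\|_t$. This is equivalent, uniformly in $\eta$, to the sum of $\eta^{-t}\|u\|_{L^p}$ and the homogeneous seminorm of order $t$. Thus $\|u\|_t\le C\|u\|_{t,\eta}$ always, and the reverse inequality holds if $u$ has spectrum in $\{|\zeta|\ge1/\eta\}$.

Choose $\eta$ so small that also $\eta\|A_\nu^{-1}\|\le1$ for all $\nu$. Then choose $R\ge\max(\lambda,\max_\nu\|A_\nu\|/\eta)$. With these choices, $\mu=A_*\tau_\nu$ has spectrum in $\{|\zeta|\ge1/\eta\}$, and the derivatives of $\chi(\eta A^{-1}\,\cdot)$ are bounded independently of the parameters.

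The form $a_*\tau_U$ is a sum of disjoint lattice translates of the pieces $\rho(\cdot/\eta-q)(\chi\circ A^{-1})\mu$. Lemma 2.1(d), applied after rescaling, gives
$$\|a_*\tau_U\|_t\le C\|a_*\tau_U\|_{t,\eta}\le C\|(\chi\circ A^{-1})\mu\|_{t,\eta}\le C\|\mu\|_{t,\eta}\le C\|\mu\|_t .$$
Since $a$ is conservative, $(a_{j*}E_jv)^\flat=d(a_{j*}\tau_{U_j})$. There are at most $C$ blocks for each pair $(i,\nu)$. Hence (3.3) yields
$$\sum_{j\ge1}\|a_{j*}E_jv\|_s\le C\lambda^{-\gamma}\|v\|_s .$$
Taking $\lambda$ large proves (c). ∎

## 4. A factorization property of conservative diffeomorphisms

We now pass from fields to diffeomorphisms. Composition is not differentiable in $X^s$, so the inverse function theorem is not available. It matters here that Theorem 3.1(c) bounds a sum of norms. Such a bound survives when the pieces are composed with different maps near the identity.

Let $\Pi_x$ be the orthogonal projection onto $T_xM$, and put $\ell(h)=\Pi\,\delta(h)$. Define a projection $P$ onto conservative fields by
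$$(Pu)^\flat=u^\flat-d^*\Delta^{-1}du^\flat .$$
It is bounded on $X^s$ and on $L^2$.

**Lemma 4.1.** *Let $h,h'$ be conservative with $|h|$ and $|h'|$ small enough. If $P\ell(h)=P\ell(h')$, then $h=h'$.*

**Proof of Lemma 4.1.** Put $u=\ell(h)$ and $u'=\ell(h')$. Then $h(x)=e(x,u(x))$, where $e(x,\cdot)$ is the local inverse of $y\mapsto\Pi_x(y-x)$ on $M$.

The form $h^*\Omega$ is a smooth function of $(x,u,\nabla u)$, and its linearization at $u=0$ is $du^\flat$. Thus
$$h^*\Omega-\Omega=du^\flat+\mathcal R(u), \tag{4.1}$$
where, by Lemma 2.1(b),
$$\|\mathcal R(u)-\mathcal R(u')\|_{s-1}\le C(\|u\|_s+\|u'\|_s)\|u-u'\|_s. \tag{4.2}$$
The hypotheses give $(u-u')^\flat=d^*\Delta^{-1}(\mathcal R(u')-\mathcal R(u))$. By (4.2), $u=u'$. ∎

**Lemma 4.2.** *Let $U$ be the set of a block. To each sufficiently small field $w\in X^s$ supported in $U$ one can assign a field $S(w)$ supported in $U$ such that $\mathrm{id}+S(w)$ is a conservative diffeomorphism and*
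$$\|S(w)-w\|_s\le C_U\big(\|dw^\flat\|_{s-1}+\|w\|_s^2\big). \tag{4.3}$$
*The map $S$ acts on each cell separately. It is Lipschitz in $X^s$ and continuous in $C^1$.*

**Proof of Lemma 4.2.** It suffices to treat one cell $Q$. For $h=\mathrm{id}+u$ on $\mathbb R^n$, formula (4.1) defines a polynomial $\mathcal R(u)$ in $\nabla u$ with no constant or linear term, and (4.2) holds. With $T$ from Lemma 2.3, consider the equation
$$u^\flat=w^\flat-T\big(dw^\flat+\mathcal R(u)\big). \tag{4.4}$$
By the contraction principle it has a unique small solution $u=S(w)$ supported in $Q$. This solution is Lipschitz in $w$ and satisfies (4.3).

The form $dw^\flat+\mathcal R(u)$ is closed, and it has integral zero if $k=n$. Indeed, this holds for smooth compactly supported $u$, and hence by $C^1$ approximation. Applying $d$ to (4.4) gives $du^\flat+\mathcal R(u)=0$. So $\mathrm{id}+u$ is conservative. It is a diffeomorphism because $u$ is small in $C^1$.

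If $w_m\to w$ in $C^1$, then every $C^1$ limit point of $S(w_m)$ is a small solution of (4.4), and so equals $S(w)$. By Lemma 2.1(c), $S(w_m)\to S(w)$. ∎

**Theorem 4.3.** *There are blocks $(U_j,a_j)$, $1\le j\le J$, and constants $C,C'$ such that the following holds for all small $\varepsilon>0$. Every conservative diffeomorphism $f$ of class $X^s$ with $|f|\le\varepsilon/C$ can be written as*
$$f=g_J\cdots g_1\,\sigma\,\tilde g_1^{-1}\cdots\tilde g_J^{-1}. \tag{4.5}$$
*Here $\sigma$ is the time-one map of a smooth conservative field $v_0$, and*
$$g_j=\mathrm{id}+S(w_j),\qquad \tilde g_j=a_jg_ja_j^{-1},$$
*with $w_j$ supported in $U_j$. Moreover $\|v_0\|_s\le C'\varepsilon$ and $\|w_j\|_s\le C'\varepsilon$.*

**Proof of Theorem 4.3.** Apply Theorem 3.1 with a number $\theta$ to be fixed in Step 3. The constants $C$ below do not depend on $\theta$. The constants in the symbols $O(\cdot)$, and the required smallness of $\varepsilon$, may depend on it. Unless stated otherwise, $O(\cdot)$ refers to the norm of $X^s$.

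Let $v$ belong to $\mathcal B=\{v\in V:\|v\|_s\le\varepsilon\}$, and put $v_j=E_jv$.

*Step 1. A product that reproduces $v$.* Let $h_0=\sigma$ be the time-one map of $v_0$. By Theorem 3.1(a), $\delta(h_0)=v_0+O(\varepsilon^2)$.

Suppose that a conservative $h_{j-1}$ with $|h_{j-1}|=O(\varepsilon)$ has been constructed. Work in the chart of the $j$-th block. Fix $\zeta_j\in C_c^\infty(\operatorname{int}U_j)$ equal to $1$ near $K_j$, and put
$$y_j=\zeta_j\cdot(h_{j-1}^{-1}-\mathrm{id}),\qquad \psi_j=\mathrm{id}+y_j,\qquad w_j=v_j\circ\psi_j .$$
The last composition is taken componentwise. We have $y_j=O(\varepsilon)$ and $w_j=O(\varepsilon)$, and both are supported in $U_j$. For small $\varepsilon$, the maps $\psi_j$ and $h_{j-1}^{-1}$ agree on a neighbourhood of $K_j$ that contains both $\psi_j^{-1}(K_j)$ and $h_{j-1}(K_j)$. Hence
$$w_j\circ h_{j-1}=v_j. \tag{4.6}$$

By the chain rule,
$$\nabla w_j=\nabla v_j\circ\psi_j+(\nabla v_j\circ\psi_j)\nabla y_j .$$
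The form $dw_j^\flat$ is a linear function of $\nabla w_j$ with constant coefficients. The first term contributes zero to it, since $dv_j^\flat=0$. Lemmas 2.1 and 2.2 therefore give $\|dw_j^\flat\|_{s-1}=O(\varepsilon^2)$. By (4.3),
$$S(w_j)=w_j+O(\varepsilon^2). \tag{4.7}$$

Put $g_j=\mathrm{id}+S(w_j)$ and $h_j=g_jh_{j-1}$. If $\kappa$ is the chart, regarded as a map into $\mathbb R^d$, then in this chart
$$\delta(g_j)=\kappa(\cdot+S(w_j))-\kappa=\nabla\kappa\;w_j+O(\varepsilon^2).$$
Compose with $h_{j-1}$. Using (4.6) and $\nabla\kappa\circ h_{j-1}=\nabla\kappa+O(\varepsilon)$, we get $\delta(g_j)\circ h_{j-1}=v_j+O(\varepsilon^2)$ on $M$. By (2.3),
$$\delta(h_j)=\delta(h_{j-1})+v_j+O(\varepsilon^2).$$
This completes the induction. Summing over $j$, we obtain
$$P\ell(h_J)=v+O(\varepsilon^2). \tag{4.8}$$

*Step 2. The conjugated product is small.* Put $\tilde g_j=a_jg_ja_j^{-1}$ and $\tilde h_j=\tilde g_j\cdots\tilde g_1$, with $\tilde h_0=\mathrm{id}$. By (3.1) and (4.7), in the chart,
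$$\tilde g_j-\mathrm{id}=a_{j*}w_j+O(\varepsilon^2).$$
Since $a_j$ is affine on each cell and $\psi_j$ preserves the cells,
$$a_{j*}w_j=(a_{j*}v_j)\circ(\mathrm{id}+a_{j*}y_j).$$
Here $a_{j*}y_j=O(\varepsilon)$. So for small $\varepsilon$, Lemma 2.2 applies with a constant independent of $\theta$, and
$$|\tilde g_j|\le C\|a_{j*}v_j\|_s+O(\varepsilon^2).$$
All the maps $\tilde h_j$ satisfy $|\tilde h_j|=O(\varepsilon)$. By (2.3), Lemma 2.2 and Theorem 3.1(c),
$$|f\tilde h_J|\le C|f|+C\sum_j|\tilde g_j|\le C(|f|+\theta\varepsilon)+O(\varepsilon^2). \tag{4.9}$$

*Step 3. A fixed point.* Define $\Phi:\mathcal B\to V$ by
$$\Phi(v)=v-P\ell(h_J)+P\ell(f\tilde h_J).$$
By (4.8) and (4.9), there is $C_1$ independent of $\theta$ such that
$$\|\Phi(v)\|_s\le C_1(|f|+\theta\varepsilon)+O(\varepsilon^2).$$
Fix $\theta=1/(4C_1)$. If $\varepsilon$ is small and $|f|\le\varepsilon/(4C_1)$, then $\Phi(\mathcal B)\subset\mathcal B$.

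The set $\mathcal B$ is convex and compact in $C^1$. We check that $\Phi$ is continuous in this topology. All objects in the construction stay bounded in $X^s$, so by Lemma 2.1(c) we may use $L^2$, $C^0$ or $C^1$ at each stage. The operators $E_j$ and $P$ are continuous in $L^2$, and $S$ is continuous in $C^1$. The remaining operations are flows, multiplication by smooth functions, composition and inversion, which are continuous in $C^0$ on these bounded sets.

By Schauder's theorem, $\Phi$ has a fixed point. There $P\ell(h_J)=P\ell(f\tilde h_J)$. Both maps are conservative and close to the identity, so Lemma 4.1 gives $h_J=f\tilde h_J$. This is (4.5). ∎

## 5. The simplicity of conservative diffeomorphism groups of finite smoothness

Recall that $M$ is closed and connected, and that $\mathcal G$ and $\mathcal H$ are the groups of class $X^s$ defined in Section 2.

**Theorem 5.1.** *Assume (2.1) and (2.2). Then every nontrivial subgroup of $\mathcal G$ normalized by $\mathcal H$ contains $\mathcal H$. In particular, $\mathcal H$ is simple. Moreover $\mathcal H=[\mathcal G,\mathcal G]$, so the abelianization of $\mathcal G$ is $H^{k-1}(M;\mathbb R)/\Gamma$.*

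**Proof of Theorem 5.1.** Let $L$ be the normal closure of $\mathcal H^\infty$ in $\mathcal H$. The group $\mathcal G^\infty$ normalizes both $\mathcal H^\infty$ and $\mathcal H$, so it normalizes $L$.

*Step 1. Elements near the identity.* Let $f$ be as in Theorem 4.3, with $\varepsilon$ small. We claim that $f\in L\sigma$.

Write $g_j=\prod_Qg_{j,Q}$, where $Q$ runs over the cells of $U_j$ and $g_{j,Q}=\mathrm{id}+S(w_j|_Q)$. The path $t\mapsto\mathrm{id}+S(tw_j|_Q)$ is admissible, and it has zero flux by (F3). Thus $g_{j,Q}\in\mathcal H$.

By the definition of a block, there are $b_Q\in\mathcal H^\infty$ with
$$\tilde g_j=\prod_Qb_Q\,g_{j,Q}\,b_Q^{-1}.$$
Hence $\tilde g_j\equiv g_j$ in $\mathcal H/L$.

By Lemma 2.5, $\sigma$ agrees with an element of $\mathcal H^\infty$ on the ball $B_3$ of the $j$-th chart in use, which contains the support of $\tilde g_j$. Hence also $\sigma\tilde g_j\sigma^{-1}\equiv\tilde g_j$. Now (4.5) gives
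$$f\sigma^{-1}=g_J\cdots g_1(\sigma\tilde g_1^{-1}\sigma^{-1})\cdots(\sigma\tilde g_J^{-1}\sigma^{-1})\equiv g_J\cdots g_1g_1^{-1}\cdots g_J^{-1}=1 .$$
This proves the claim.

In (4.5), replace each $w_j$ by $tw_j$ and $\sigma$ by the time-$t$ map of $v_0$. We obtain a path from the identity to $f$ that stays uniformly close to the identity. By (F1) and (F3), its flux is $[v_0^\flat]$. By (F2), every path to $f$ that stays close to the identity has this flux.

*Step 2. We show that $L=\mathcal H$.* Let $f\in\mathcal H$ be the endpoint of an admissible path $(f_t)$ of zero flux. By Lemma 2.2 and compactness, there is a subdivision $0=t_0<\dots<t_m=1$ such that
$$|f_tf_{t_{i-1}}^{-1}|\le\varepsilon/C\qquad\text{for }t_{i-1}\le t\le t_i .$$
By Step 1, $f_{t_i}f_{t_{i-1}}^{-1}\in L\sigma_i$, where $\sigma_i$ is the time-one map of a smooth conservative field whose flow has the same flux as the $i$-th subpath.

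Since $\mathcal G^\infty$ normalizes $L$, we get $f\in L\,\sigma_m\cdots\sigma_1$. The fluxes of these flows add up to zero. So $\sigma_m\cdots\sigma_1\in\mathcal H^\infty\subset L$, and $f\in L$.

*Step 3. Normal subgroups.* Let $N\subset\mathcal G$ be a nontrivial subgroup normalized by $\mathcal H$. Choose $\phi\in N$ and a small ball $B$ with $\phi(B)\cap B=\emptyset$. Choose noncommuting $b,b'\in\mathcal H^\infty$ supported in $B$.

The commutator $[b,\phi]=(b\phi b^{-1})\phi^{-1}$ lies in $N$. It is the product of $b$ and a map supported in $\phi(B)$, which commutes with $b'$. Therefore
$$[b,b']=[[b,\phi],b']\in N .$$
So $N\cap\mathcal H^\infty$ is a nontrivial normal subgroup of $\mathcal H^\infty$. By Lemma 2.4, $N\supset\mathcal H^\infty$. Since $\mathcal H$ normalizes $N$, Step 2 gives $N\supset L=\mathcal H$.

Finally, $\mathcal H$ is simple and nonabelian, so $\mathcal H=[\mathcal H,\mathcal H]\subset[\mathcal G,\mathcal G]$. The reverse inclusion follows from (2.4). ∎

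**Remark 5.2.** Let $r\ge2$ be an integer, and let $f$ be the endpoint of a $C^r$-continuous volume preserving isotopy of zero flux. By Theorem 5.1, $f$ is a product of commutators of volume preserving diffeomorphisms of class $W^{r,p}$, for each $p\in(n,\infty)$. The same holds in the symplectic case when $r\ge n$. We do not prove that the factors can be chosen in $C^r$, because the multipliers of Section 3 and the operators $P$ and $T$ do not satisfy the required bounds in integer $C^r$ norms. The symplectic case with $n\ge4$, $p\ne2$ and $s\le n-1$ is also left open.
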